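# Homotopy invariance of configuration spaces in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact oriented smooth manifold of dimension $n\geq 5$ which has the homotopy type of a finite complex of dimension at most $n-2$. We prove that the configuration spaces of $M$ depend only on the homotopy type of the pair $(M,\partial M)$. The result is integral and equivariant, and it holds for any number of points and any fundamental group. The proof has two parts. First, we show that over a complex of dimension at most $n-2$, the fibrewise configuration spaces of an oriented vector bundle of rank $n$ depend only on its spherical fibration. This uses knots in codimension two and supersingular elliptic curves. Second, we pass from tangent bundles to manifolds by comparing configurations with their spaces of extensions.

## 1 Introduction

**Spaces of extensions.** The brane action of Toën and Mann–Robalo attaches to an operation of a coherent $\infty$-operad its space of extensions, which parametrizes the ways of adding one input. Pourcelot [Po] constructed it for coloured operads with non-trivial unary operations, including the operad $\mathbb E_M$ of little disks in a manifold $M$. There the spaces of extensions are punctured disks. Their global counterpart, for a configuration $S\subset M$, is the punctured manifold $M\smallsetminus S$.

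Each of these spaces is a homotopy invariant of $(M,\partial M)$. By contrast, the operad $\mathbb E_M$ and the configuration spaces $\mathrm{Conf}_k(M)$ are defined by injectivity conditions, which homotopy equivalences do not respect. One would like to know how much more information they contain.

**The homotopy invariance problem.** Longoni and Salvatore [LS] found homotopy equivalent lens spaces with inequivalent configuration spaces. The positive results in the literature concern suspensions [AK], real homotopy types under simple connectivity hypotheses [CW, I1, CILW], or a bounded number of points. Recently Idrissi [I2] proved invariance of $\mathrm{Conf}_k(M)$ for closed $c$-connected manifolds when $k\leq c$, and invariance of a Postnikov truncation for all $k$. His introduction surveys the subject.

For general fundamental groups, the integral results that we know of concern products. Raptis and Salvatore [RS] treat two points in $M\times\mathbb R$, and Jourdan [J] reduces the ordered configuration spaces of $M\times \mathbb R$ to two-point data on $M$.

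### Main results

Configurations are always taken in the interior of a manifold.

**Theorem A.** *Let $f\colon(M,\partial M)\to(N,\partial N)$ be a homotopy equivalence of pairs between compact connected oriented smooth manifolds of dimension $n\geq5$. Assume that $M$ is homotopy equivalent to a finite complex of dimension at most $n-2$. Then for every $k$ there is a $\Sigma_k$-equivariant homotopy equivalence $\mathrm{Conf}_k(M)\simeq\mathrm{Conf}_k(N)$, covering $f^k$ up to homotopy.*

We obtain more precisely an equivalence $X_{\leq k}(\mathring M)\simeq X_{\leq k}(\mathring N)$. The diagram $X_{\leq k}$, defined in section 2, records configurations of at most $k$ points together with the ways of permuting points, forgetting them and letting them collide.

Such an equivalence can be differentiated. Since $f$ need not preserve Pontryagin classes, we must first prove that the resulting tangential structure does not see them.

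**Theorem B.** *Let $n\geq5$ and $k\geq2$. Let $\xi,\eta$ be oriented vector bundles of rank $n$ over a finite complex $B$ of dimension at most $n-2$. Then every fibre homotopy equivalence $\varphi\colon S(\xi)\to S(\eta)$ is induced, up to homotopy, by an equivalence of bundles of diagrams $X_{\leq k}(\xi)\simeq X_{\leq k}(\eta)$.*

**Corollary C.** *For every $k$, the $\Sigma_k$-equivariant homotopy type of $\mathrm{Conf}_k(Y)$, and hence the homotopy type of the unordered configuration space, depends only on:*

1. *the proper homotopy type of $Y$, if $Y$ is a connected smooth complex affine variety of dimension at least $3$;*
2. *the homotopy type of $M$, if $Y=M\times\mathbb R^2$ with $M$ closed, connected, oriented and smooth;*
3. *the homotopy type of $Y$, if $Y$ is closed, simply connected and smooth.*

The last case is the homotopy invariance conjecture as stated in [I2]. Our equivalences are constructed for each finite $k$, and we do not claim that they can be chosen compatibly as $k\to\infty$.

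**Origin of the methods.** The use of inseparable maps to compare bundles goes back to Quillen's approach to the Adams conjecture [Q], and the arithmetic argument of section 4.2 is Sullivan's [Su]. Étale methods were applied to configuration categories by Boavida de Brito and Horel [BH]. Lemma 5.4 is a variant of the locality theorem of Boavida de Brito and Weiss [BW], and the passage to closed manifolds is a form of their Alexander trick. The main new construction is that of section 3.

**Organization of the paper.** Section 2 introduces diagrams and their $p$-completions. In section 3 we produce maps of completed diagrams from families of homology circles. Theorem B is deduced in section 4. Section 5 deals with spaces of extensions, and section 6 proves theorem A and corollary C.

**Notations and conventions.** Categories are $\infty$-categories and limits are homotopy limits. For a prime $p$, we write $\Bbbk=\overline{\mathbb F}_p$, and $C^*$ denotes cochains with coefficients in $\mathbb F_p$. Algebras are $\mathbb E_\infty$-algebras, and $D(-)$ is the derived category of sheaves. The monoid of self-equivalences of $S^{n-1}$ is $G(n)$. We use two facts about completion.

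- **(C1)** For a nilpotent space $K$ of finite type, $K\to\mathrm{Map}_{\mathrm{Alg}}(C^*K,\Bbbk)$ is a $p$-completion [Ma].
- **(C2)** In a finite limit of simply connected spaces of finite type, each component is nilpotent of finite type. Its $p$-completion is the corresponding component of the limit of the $p$-completions. This follows by induction from the case of pullbacks [MP].

## 2 Diagrams of diagonals

### 2.1 Definitions

For a finite set $I$, let $\mathrm{Part}(I)$ be the poset of its partitions, with coarser partitions below finer ones. Let $Y$ be a topological $n$-manifold. A partition $\lambda$ determines a diagonal $\Delta_\lambda\colon Y^\lambda\to Y^I$ and a stratum $j_\lambda\colon\mathrm{Conf}_\lambda(Y)\to Y^I$. Let $X_I(Y)$ be the exit path category of this stratification [HA, Appendix A].

A *diagram* is a contravariant functor $I\mapsto X_I$ from finite sets to categories, with $X_\emptyset=*$, together with natural conservative functors $X_I\to\mathrm{Part}(I)$. Its restriction to sets of cardinality at most $k$ is denoted $X_{\leq k}$. Its *chain spaces* are the spaces of lifts to $X_I$ of chains $\lambda_0\leq\dots\leq\lambda_r$. For $r=0$ we call them *strata*.

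Let $z\in Y^I$ have type $\lambda$, and choose disjoint disks $D_b$, $b\in\lambda$, around its distinct coordinates. Then

$$X_I(Y)_{z/}\simeq\prod_{b\in\lambda}X_b(D_b).\tag{1}$$

In particular a constant tuple is initial in $X_I(\mathbb R^n)$.

For $y\in X_{\{1\}}$, the undercategories of the constant tuples at $y$ form a diagram $T_yX$. A morphism of diagrams induces morphisms between these, which we call its *derivative*. By (1), the diagrams $T_yX(Y)$ form the bundle $X(\tau_Y)$ associated with the tangent microbundle. A morphism $X(\mathbb R^n)\to X(\mathbb R^n)$ restricts to a self-map of $\mathrm{Conf}_2(\mathbb R^n)\simeq S^{n-1}$, which we call its *sphere map*.

**Lemma 2.1.** *The space $\mathrm{Map}(X_{\leq k}(\mathbb R^n),X'_{\leq k})$ is a finite limit of chain spaces of $X'$, naturally in $X'$.*

*Proof.* Cut $(\mathbb R^n)^I$ by all the hyperplanes on which two points share a coordinate, and let $P_I$ be the poset of faces. This refines the stratification by diagonals, so $P_I\to X_I(\mathbb R^n)$ is a localization [AFT]. By conservativity we may replace $X(\mathbb R^n)$ by $P$.

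The nerve of $P$ is a presheaf on the product of $\Delta$ and the category of non-empty sets of cardinality at most $k$. It has finitely many non-degenerate elements. The last face of a non-degenerate chain separates all the elements of $I$, so $\Sigma_I$ acts freely on such chains. The skeletal filtration therefore presents this nerve as a finite homotopy colimit of representables. ∎

### 2.2 Completion

Assume $Y$ oriented and $n\geq3$. Let $\mathcal S_I(Y)\subset D(Y^I;\mathbb F_p)$ be the stable subcategory generated by the sheaves $1_\lambda=\Delta_{\lambda*}\mathbb F_p$. These sheaves are idempotent algebras. The subcategories $\mathcal S_I(Y)$ are preserved by tensor products, and by pullback along the maps $Y^J\to Y^I$.

Define $\widehat X_I(Y)$ as the category of exact, $\mathbb F_p$-linear, symmetric monoidal functors $\mathcal S_I(Y)\to\mathrm{Mod}_\Bbbk$. Such a functor has a unique *type* $\nu\in\mathrm{Part}(I)$ such that it sends $1_\lambda$ to $\Bbbk$ for $\lambda\geq\nu$ and to $0$ otherwise. Thus $\widehat X(Y)$ is a diagram. We put $\widehat Y=\widehat X_{\{1\}}(Y)$.

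Constructible sheaves are functors on exit paths [HA, A.9], [PT]. Consequently $\widehat X(Y)$ is a functor of $X(Y)$, and taking stalks gives a morphism $X(Y)\to\widehat X(Y)$. More generally, a morphism $X(Y')\to\widehat X(Y)$ amounts to exact linear symmetric monoidal functors

$$\mathcal S_I(Y)\to D(Y'^I;\Bbbk),\qquad 1_\lambda\mapsto1_\lambda,\tag{2}$$

natural in $I$.

**Lemma 2.2.**

1. *The stratum of type $\mu$ of $\widehat X_I(Y)$ is $\mathrm{Map}_{\mathrm{Alg}}(C^*\mathrm{Conf}_\mu(Y),\Bbbk)$.*
2. *For $z\in Y^I$, the strata of $\widehat X_I(Y)_{z/}$ are the $p$-completions of those of $X_I(Y)_{z/}$.*
3. *For every diagram $X'$, the space $\mathrm{Map}(X',\widehat X(Y))$ is local for mod $p$ homology equivalences.*

*Proof.* By purity, $\Delta_\lambda^!1_\mu$ is a shift of the constant sheaf on a diagonal. The localization triangles then show that $j_{\mu*}\mathbb F_p$ differs from $1_\mu$ by a finite extension of shifts of sheaves $1_\lambda$ with $\lambda<\mu$. So $j_\mu^*$ is a monoidal localization of $\mathcal S_I(Y)$ onto the category of finite $C^*\mathrm{Conf}_\mu(Y)$-modules, with right adjoint $j_{\mu*}$. The functors of type $\mu$ are exactly those of the form $x\circ j_\mu^*$. This proves 1.

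By adjunction, a monoidal transformation $z\to x\circ j_\mu^*$ is the same as one $z\circ j_{\mu*}\to x$. This in turn is a map of $C^*\mathrm{Conf}_\mu(Y)$-algebras $(j_{\mu*}\mathbb F_p)_z\to\Bbbk$. Letting $x$ vary, we find that the stratum in 2 is $\mathrm{Map}_{\mathrm{Alg}}((j_{\mu*}\mathbb F_p)_z,\Bbbk)$. This stalk is the cochain algebra of the corresponding stratum of (1), so (C1) applies.

A map $K\to\mathrm{Map}(X',\widehat X(Y))$ is a natural family of monoidal functors from $\mathcal S_I(Y)$ to the stable subcategory of $\mathrm{Fun}(K\times X'_I,\mathrm{Mod}_\Bbbk)$ generated by the $1_\lambda$. The mapping complexes between these generators are cochains on $K$ with constant coefficients. Hence this subcategory is invariant under mod $p$ equivalences in $K$, which proves 3. ∎

It follows that the chain spaces of $\widehat X(\mathbb R^n)$ are the $p$-completions of those of $X(\mathbb R^n)$, which are products of configuration spaces of $\mathbb R^n$. It also follows that $\widehat X(D)\simeq T_y\widehat X(Y)$ for a disk $D\subset Y$ around $y$.

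## 3 A Frobenius construction

This section produces morphisms (2) which do not come from embeddings. We build them from *lax morphisms*: families of exact lax symmetric monoidal functors $F_I$, with coherent monoidal transformations $\alpha^*F_I\to F_J\alpha^*$ for $\alpha\colon I\to J$. Inverse image functors are strict morphisms, and their right adjoints are lax morphisms [HA, 7.3.2]. We fix the prime $p$ and write $T=(\mathbb R/\mathbb Z)^2$.

### 3.1 Killing local systems on a torus

Let $m$ be prime to $p$. Let $\mathcal K_I(m)\subset D(T^I;\Bbbk)$ be the stable subcategory generated by the sheaves $\Delta_{\lambda*}\mathcal L_\chi$, where $\mathcal L_\chi$ is the local system of a character $\chi\colon\pi_1(T^\lambda)\to\mu_m(\Bbbk)$.

**Proposition 3.1.** *There is a linear lax morphism $R\colon\mathcal K_\bullet(m)\to\mathcal K_\bullet(1)$ which restricts to the identity on $\mathcal K_\bullet(1)$ and kills $\Delta_{\lambda*}\mathcal L_\chi$ for all $\chi\neq1$.*

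*Proof.* Write $m=\ell^am'$, where $\ell$ is a prime not dividing $m'$. By induction, it suffices to construct a lax retraction $\mathcal K_\bullet(m)\to\mathcal K_\bullet(m')$ killing the generators with $\chi^{m'}\neq1$. We may work with a finite coefficient field containing $\mu_m$ and extend scalars afterwards.

Choose an elliptic curve $\mathcal E$ over $\overline{\mathbb Z}_\ell$ with supersingular reduction, and isomorphisms $\overline{\mathbb Q}_\ell\cong\mathbb C$ and $\mathcal E(\mathbb C)\cong T$. Artin's comparison theorem embeds $\mathcal K_I(m)$ in the étale derived category of the generic fibre of $\mathcal E^I$. The nearby cycle functors $\psi=i^*j_*$ form a lax morphism from there to sheaves on the special fibres.

The generators of $\mathcal K_I(m')$ extend over $\overline{\mathbb Z}_\ell$ as lisse sheaves on diagonals, because multiplication by $m'$ is étale. By local acyclicity, $\psi$ sends each one to the special fibre of its extension. Hence $\psi$ is a strict morphism on $\mathcal K_\bullet(m')$.

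It is also fully faithful there. Indeed, by relative purity the mapping complexes between generators are shifted cohomologies of lisse sheaves on powers of $\mathcal E$. These agree on the two fibres by smooth and proper base change [SGA4, XVI].

Next, the map $[m]\colon\mathcal E^\lambda\to\mathcal E^\lambda$ is finite, so it commutes with $\psi$. On the generic fibre, $[m]_*1$ is the sum of all the $\mathcal L_\chi$, and $[m']_*1$ is the sum of those with $\chi^{m'}=1$. On the special fibre, $[\ell^a]$ is a universal homeomorphism, by supersingularity. Therefore $\psi$ inverts the inclusion $[m']_*1\to[m]_*1$ and kills the other summands.

The required retraction is $\psi$ followed by the inverse of its restriction to $\mathcal K_\bullet(m')$. ∎

We need this with parameters in a manifold $V$. Let $\mathcal R_I(V)\subset D((V\times T)^I;\Bbbk)$ be the stable subcategory generated by the sheaves $\mathcal G\boxtimes K$, with $\mathcal G$ bounded on $V^I$ and $K\in\mathcal K_I(m)$. Purity and homotopy invariance give

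$$\mathrm{Hom}(\mathcal G\boxtimes K,\mathcal G'\boxtimes K')\simeq\mathrm{Hom}(\mathcal G,\mathcal G'\otimes\mathrm{Hom}(K,K')).$$

So $\mathcal R_I(V)$ is a full subcategory of $D(V^I)\otimes_\Bbbk\mathrm{Ind}\,\mathcal K_I(m)$. Thus $\mathrm{id}\otimes R$ defines a lax morphism on $\mathcal R_\bullet(V)$, natural in $V$, which we still call $R$.

### 3.2 A family of homology circles

Let $n\geq 5$, and let $f\colon Z\to Z'$ be a homotopy equivalence of closed simply connected smooth manifolds of dimension $d\geq n$. We use the following theorem of Cappell and Shaneson [CS].

> *A homotopy equivalence from a closed simply connected PL $d$-manifold, $d\geq 5$, to a compact PL $(d+2)$-manifold is homotopic to a PL embedding, in general not locally flat.*

Embed $Z$ in this way in the interior of $W=Z'\times D^2$. Triangulate $W$ so that $Z$ is a full subcomplex. Let $L$ be the full subcomplex on the other vertices, which is a deformation retract of $W\smallsetminus Z$.

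For a simplex $s$ of $Z$, put $L_s=L\cap\mathrm{lk}_W(s)$. This is a deformation retract of $\mathrm{lk}_W(s)\smallsetminus\mathrm{lk}_Z(s)$, so it is a homology circle by Alexander duality. The cycle $Z$ is homologous to a cycle in $\partial W$, so its Thom class is the coboundary of a class in $H^1(L;\mathbb Z)$. Represent this class by a PL map $g\colon L\to\mathbb R/\mathbb Z$. Then $g$ is a homology equivalence on every $L_s$.

Let $s(v)$ be the simplex whose interior contains $v\in Z$, and put

$$E_Z=\{(v,y)\in Z\times L: y\in L_{s(v)}\},\qquad Y_Z=E_Z\times\mathbb R/\mathbb Z.$$

The segments from $v$ to $y$ identify $E_Z\times(0,1)$ with an open subset of $W$. Hence $Y_Z$ is a closed oriented topological manifold. Let $q\colon Y_Z\to Z$ be the projection. The map

$$\beta\colon Y_Z\to Z'\times T,\qquad(v,y,t)\mapsto(f(v),g(y),t)$$

is a homology equivalence. Consider the region of $W$ between $E_Z\times\{1/2\}$ and $\partial W$, multiplied by $\mathbb R/\mathbb Z$. It provides a stable isomorphism $b\colon\tau_{Y_Z}\cong\beta^*\tau_{Z'\times T}$ and a normal cobordism from $(\beta,b)$ to the identity.

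We now lower the dimension to $n$. Put $e=d-n+2$, and choose points $w_i\in\mathbb R^e$ in general position, indexed by the vertices of $Z$. Let $u\in\mathbb R^e$ act on $Z$ by multiplying the $i$-th barycentric coordinate by $\exp\langle u,w_i\rangle$ and renormalizing. This preserves every open simplex.

Let $Z_1$ be the complement of the $(e-1)$-skeleton. It has the homotopy type of the dual $(n-2)$-skeleton, and $Z_1\to Z$ is $(n-2)$-connected. On the open star of an $e$-simplex, the logarithms of the ratios of its barycentric coordinates define an equivariant map to an $\mathbb R^e$-torsor. Hence

$$\varpi\colon Z_1\to P=Z_1/\mathbb R^e$$

is a principal bundle. The space $P$ is locally $\mathbb R^{\dim s-e}\times\mathrm{cone}(\mathrm{lk}_Z(s))$, so it is a non-Hausdorff manifold of dimension $n-2$.

The simplex $s(v)$ makes sense for $v\in P$. We define $E_V$ and $Y_V$ by the same formulas as above, for $V$ open in $Z$ or in $P$. The same logarithmic coordinates, used in $W$, show that $Y_P$ is locally Euclidean of dimension $n$.

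### 3.3 Winding

**Proposition 3.2.** *For $V$ a Hausdorff open subset of $Z$ or of $P$, there is a morphism $\sigma_V\colon X(V\times T)\to\widehat X(Y_V)$, natural for inclusions of open subsets.*

*Proof.* For $a\in\mathbb N$, define

$$\pi_a\colon Y_V\to V\times T,\qquad(v,y,t)\mapsto(v,\,g(y)+at,\,t).$$

Choose a non-principal ultrafilter $\mathcal U$ containing the set of factorials, and view it as a point of the Stone–Čech compactification $\overline{\mathbb N}$. Pulling back, pushing forward and restricting along

$$Y_V^I\longleftarrow\mathbb N\times Y_V^I\xrightarrow{(a,\pi_a^I)}\overline{\mathbb N}\times(V\times T)^I\longleftarrow\{\mathcal U\}\times(V\times T)^I$$

defines a lax morphism $\Psi$ on sheaves of $\mathbb F_p$-modules. A stalk of $\Psi(1)$ is the colimit, over neighbourhoods $O$ of the point, of the ultraproducts $\prod_{\mathcal U}C^*((\pi_a^I)^{-1}O)$. Moreover $\Psi(1_\lambda)=\Delta_{\lambda*}\Psi(1)$.

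**Step 1.** We first recall an observation of Milnor [Mi]. Let $\widetilde L_s$ be the infinite cyclic cover of $L_s$, with deck transformation $h$ and with $u\colon\widetilde L_s\to\mathbb R$ lifting $g$. By the Wang sequence, $h-1$ is bijective on $\widetilde H_*(\widetilde L_s;\mathbb F_p)$. This is a finitely generated $\mathbb F_p[h^{\pm1}]$-module, so it is finite.

For a bounded interval $A=(a_0,a_1)$, Mayer–Vietoris gives

$$H_*(\widetilde L_s,u^{-1}A)\cong H_*(\widetilde L_s,u^{-1}(-\infty,a_1))\oplus H_*(\widetilde L_s,u^{-1}(a_0,\infty)).$$

This group is finite, and each class dies when $A$ is enlarged enough. By periodicity there is a constant $c$, independent of $A$, such that enlarging $A$ by $c$ on both sides induces zero.

**Step 2.** We compute $\Psi(1)$. Let $V'$ be a conical neighbourhood of $v$, and put $s=s(v)$. Let $J,J'$ be short arcs, lifted to intervals of $\mathbb R$. Contracting $V'$ to $v$ gives

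$$\pi_a^{-1}(V'\times J\times J')\simeq u^{-1}(J-aJ')\subset\widetilde L_s.$$

If we shrink $J'$ at both ends, then for large $a$ the interval $J-aJ'$ shrinks by more than $c$ at both ends. By step 1, the stalk of $\Psi(1)$ is therefore $C^*(\widetilde L_s)$. In arity $I$, the same argument with $|I|$ successive shrinkings gives the tensor product of these stalks.

Over $V\times J\times J'$, these identifications all come from one lift of $\pi_a^{-1}(V\times J\times J')$ to the infinite cyclic cover of $E_V$. So $\Psi(1)$ is locally constant along $T$. On cohomology sheaves its two monodromies are $h^{\pm1}$ and $h^{\pm a}$, and the latter is trivial when $a$ is a large factorial.

Now $h$ has finite order on $\widetilde H^*(\widetilde L_s)$ and does not have the eigenvalue $1$. There are finitely many simplices $s$. Thus, for a suitable $m$, the cone of the unit $1\to\Psi(1)\otimes\Bbbk$ is a finite extension of sheaves $\mathcal G\boxtimes\mathcal L_\chi$ with $\chi\neq1$ and $\chi^m=1$.

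**Step 3.** By step 2, the lax morphism $F=R\circ(\Psi\otimes\Bbbk)$ is defined on $\mathcal S_\bullet(Y_V)$. By proposition 3.1, it sends the algebra $1_\lambda$ to the algebra $1_\lambda$. On the generators, its lax structure maps are therefore algebra endomorphisms of idempotent algebras, and hence equivalences. By exactness $F$ is strict, so it is a family of the form (2). ∎

### 3.4 The sphere map

For a closed manifold $A$, let $[A]\in\pi_0(A^{-\tau})$ be the Pontryagin–Thom class. Consider a stable equivalence of tangent spherical fibrations covering a homology equivalence. We call it *canonical* if it preserves these classes. By Atiyah duality, a canonical equivalence is unique up to homotopy. The same applies after $p$-completion. For example, $b$ is canonical.

**Lemma 3.3.** *The sphere maps of the derivatives of the $\sigma_V$, for $V\subset P$, followed by $b$, stabilize over $P\times\{0\}\simeq Z_1$ to the $p$-completion of the canonical equivalence of $f$.*

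*Proof.* The functor $F$ is defined on every sheaf whose image under $\Psi\otimes\Bbbk$ lies in $\mathcal R_I(V)$. By construction it commutes with pullback along $\varpi$, and with tensoring by constructible sheaves pulled back from $V^I$.

**Step 1.** We show that $\beta\sigma_Z\simeq f\times\mathrm{id}_T$ after completion. Linearity over $Z$ shows that $q\sigma_Z$ is the projection to $Z$.

For the second component, let $\mathcal A$ be the sheaf of functions on a finite $p$-power cover of $T$. For $\mathcal U$-almost all $a$ we have $\pi_a^*\mathcal A\cong\pi_0^*\mathcal A$. This gives an algebra map $\mathcal A\to F(\pi_0^*\mathcal A)$ which is equivariant for the deck group. It is a map of torsors, hence an isomorphism. So the second component of $\beta\sigma_Z$ is the projection to $\widehat T$. In particular $\sigma_Z$ is a mod $p$ equivalence.

**Step 2.** We show that the sphere map $\varphi$ of $\sigma_Z$ is canonical. For a manifold $A$, let $S^\tau$ be the fibrewise compactification of its tangent bundle. The non-unital algebra $\mathcal T_A=\Delta^!1$ consists of the fibrewise reduced cochains of $S^\tau$. The counit $\Delta_*\mathcal T_A\to1$ is induced by the collapse map $c_A\colon A\times A\to S^\tau$, which lies over the second projection.

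Apply $F$ to the counit for $Y_Z$ and take the adjoint. This gives a map $\theta\colon F\mathcal T_{Y_Z}\to\mathcal T_{Z\times T}$ compatible with the counits. By the proof of lemma 2.2(2), $\theta$ is induced by the suspension of $\varphi$. The spaces involved are mod $p$ equivalent to nilpotent spaces of finite type, so (C1) yields a homotopy

$$c_{Y_Z}\circ(\sigma_Z\times\sigma_Z)\simeq\varphi\circ c_{Z\times T}\quad\text{over }\widehat Y_Z.$$

Slant product with $c_A$ is the Atiyah duality isomorphism $\pi_0(A^{-\tau})\cong\pi^0(A)$, and it sends $[A]$ to $1$. The homotopy shows that $(\sigma_Z,\varphi)_*[Z\times T]$ is dual to a class whose pullback along $\sigma_Z$ is $1$. So it equals $[Y_Z]$. Together with step 1, this shows that $b\varphi$ is the canonical equivalence of $f\times\mathrm{id}_T$.

**Step 3.** Let $V\subset P$ and $V^+=\varpi^{-1}V$. The diagonal $V^+\subset V^+\times_VV^+$ has normal bundle $\mathbb R^e$, trivialized by the action. The counit for $Y_{V^+}$ is obtained by pulling back the counit for $Y_V$ and tensoring with the counit of this diagonal. The same holds for $V^+\times T$.

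Since $F$ commutes with both operations, $\theta_{V^+}=\varpi^*\theta_V\otimes\widetilde C^*(S^e)$, naturally in $V$. By (C1), the restriction of $\varphi$ over $Z_1$ is the $e$-fold suspension of the sphere map of the $\sigma_V$. ∎

## 4 Proof of theorem B

We may assume that $B$ is connected and that $\varphi$ has degree one. The triple $(\xi,\eta,\varphi)$ is then classified by a map to $BSO(n)\times_{BSG(n)}BSO(n)$, which is simply connected. After attaching $2$-cells, we may therefore assume that $B$ is simply connected.

### 4.1 At a prime

**Proposition 4.1.** *For every prime $p$, there is an equivalence $\widehat X(\xi)\simeq\widehat X(\eta)$ over $B$ whose sphere map is homotopic to the completion of $\varphi$.*

*Proof.* Take a high-dimensional compact thickening of $B$ with stable tangent bundle $\xi$. The pair $(\eta,\varphi)$ is a normal invariant on it. By the $\pi$–$\pi$ theorem [Wa, Theorem 3.3], this invariant is represented by a homotopy equivalence of pairs. On boundaries we obtain $f\colon Z\to Z'$ as in section 3.2, together with a map $B\to Z$. Along this map, $\tau_Z$, $f^*\tau_{Z'}$ and the canonical equivalence pull back stably to $\xi$, $\eta$ and $\varphi$. Since $\dim B\leq n-2$, the map lifts to $Z_1\simeq P$.

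Let $\eta_P$ be a bundle of rank $n$ on $P$ stably isomorphic to $f^*\tau_{Z'}$. Then $b$ gives a stable isomorphism $\tau_{Y_P}\cong q^*\eta_P$, which is pulled back from $E_P$. The space $E_P$ has the homology of $P\times S^1$, so its cohomology vanishes in degrees at least $n$. Moreover $\mathrm{Top}/\mathrm{Top}(n)$ is $(n-1)$-connected [KS, Essay V]. Hence $b$ destabilizes to an isomorphism of oriented $\mathbb R^n$-bundles. In the same way, $\tau_P\oplus\mathbb R^2\cong\xi$ over $B$.

Let $V$ range over the open disks of $P$, whose homotopy colimit is $P$, and let $\eta_V$ be the fibre of $\eta_P$ over $V$. The destabilized $b$ gives natural maps

$$Y_V\to\mathrm{Map}(\widehat X(\eta_V),\widehat X(Y_V)).$$

Since $C^*Y_V\simeq C^*T$, the map $Y_V\to\widehat Y_V\simeq\widehat T$ is a mod $p$ equivalence. By lemma 2.2(3), the displayed maps extend uniquely over $\widehat Y_V$. We obtain equivalences $\widehat X(\eta_V)\simeq T_y\widehat X(Y_V)$, natural in $V$ and in $y\in\widehat Y_V$.

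The derivatives of the $\sigma_V$ along $V\times\{0\}$ now assemble into a map $X(\tau_P\oplus\mathbb R^2)\to\widehat X(\eta_P)$. Pull it back to $B$ and extend it to the completion. This gives a map $\widehat X(\xi)\to\widehat X(\eta)$.

By lemma 3.3, its sphere map is stably homotopic to $\varphi$. Since $G(n)\to G$ is $(n-1)$-connected, it is homotopic to $\varphi$. Finally, the mod $p$ cohomology of each chain space is finite-dimensional and is generated by classes pulled back from arity two. So the map is an equivalence. ∎

### 4.2 Assembling the primes

*Proof of theorem B.* Let $A$ be the identity component of $\mathrm{Aut}(X_{\leq k}(\mathbb R^n))$, and let $A_p$ be that of $\mathrm{Aut}(\widehat X_{\leq k}(\mathbb R^n))$. Endomorphisms of $\widehat X_{\leq k}(\mathbb R^n)$ are the same as maps into it from $X_{\leq k}(\mathbb R^n)$. So by lemma 2.1 and (C2), $BA$ is simply connected of finite type and $BA_p$ is its $p$-completion.

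The data $(\xi,\eta,\varphi)$ give two lifts to $BA$ of one map $B\to BSG(n)$. We must show that these lifts are homotopic.

Trivialize the data at a base point. Apply proposition 4.1 to $B\vee B$, with $(\xi,\eta,\varphi)$ on one summand and $(\xi,\xi,\mathrm{id})$ on the other. Compose the first resulting equivalence with the inverse of the second. The composite still induces $\varphi$, and it is the identity at the base point. It therefore takes its values in $A_p$. So the two lifts become homotopic after completion at every prime.

We conclude by Sullivan's argument [Su]. Let $\Phi$ be the fibre of $BA\to BSG(n)$. Let $\Gamma_j$ be the space of lifts to the $j$-th stage of its Moore–Postnikov tower, which is principal. Suppose that the two lifts are homotopic in $\Gamma_{j-1}$. The obstruction to a homotopy in $\Gamma_j$ lies in the finitely generated abelian group

$$\mathrm{coker}\big(\pi_1\Gamma_{j-1}\to H^j(B;\pi_j\Phi)\big).$$

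By (C2), the corresponding group for the $p$-completed problem is its tensor product with $\mathbb Z_p$. The obstruction vanishes there for all $p$, so it is zero. Since $B$ is finite, the induction ends. ∎

## 5 Comparison with spaces of extensions

### 5.1 Statement of the result

In this section $f\colon(M,\partial M)\to(N,\partial N)$ is any homotopy equivalence of compact connected oriented smooth $n$-manifolds, with $n\geq5$.

Let $U\subset\mathring M$ be open. For $A=M$ or $A=U\sqcup\partial M$, write $X_I(U;A)$ for the exit path category of $U^I\times A$, stratified by $\mathrm{Part}(I\sqcup+)$. Thus we allow one extra point to move in $A$. We use the same notation for $N$.

**Definition 5.1.** Let $\mathcal Q_k(U)$ be the space of the following data:

- a morphism $\sigma\colon X_{\leq k}(U)\to X_{\leq k}(\mathring N)$;
- functors $\rho_I\colon X_I(U;M)\to X_I(\mathring N;N)$ over $\mathrm{Part}(I\sqcup+)$, natural for $|I|<k$, which cover $\sigma_I$, extend $\sigma_{I\sqcup+}$, and extend $\sigma_I\times f$ on $U^I\times\partial M$;
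- a homotopy $\rho_\emptyset\simeq f$ relative to $\partial M$.

This is a contravariant functor of $U$. Over a configuration $S\subset U$, the functor $\rho$ gives a map of spaces of extensions $M\smallsetminus S\to N\smallsetminus\sigma(S)$.

**Theorem 5.2.** *Let $O\subset\mathring M$ be an open subset with the homotopy type of a finite complex of dimension at most $n-2$. For every $k$, there is a point of $\mathcal Q_k(O)$ for which the derivative of $\sigma$ is an equivalence.*

### 5.2 A connectivity estimate

For a finite subset $S\subset\mathring M$, let $\mathcal H(S)$ be the space of the following data:

- a configuration $y\in\mathrm{Conf}_S(N)$;
- maps of tangent spheres $\varphi_x\colon S_xM\to S_{y(x)}N$, for $x\in S$;
- a map $\gamma\colon M\smallsetminus S\to N\smallsetminus y$ extending the $\varphi_x$ and $f|_{\partial M}$;
- a homotopy, relative to $\partial M$, from the resulting map $M\to N$ to $f$.

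The middle two items amount to a stratified functor from the exit paths of $(M,S)$ to those of $(N,y)$. Forgetting points makes the spaces $\mathcal H(S')$, $S'\subset S$, into a cube, with $\mathcal H(\emptyset)\simeq*$.

Each $\varphi_x$ has degree $\pm1$. The map $\gamma$ is an isomorphism on $\pi_1$, and on the homology of universal covers by the five lemma. So *$\gamma$ is always a homotopy equivalence*.

We need two results on embeddings. Let $E$, $E^b$ and $E^h$ denote the spaces of smooth, block and Poincaré embeddings, as in [GK]. Let $D,Q_1,\dots,Q_r$ be disjoint closed $n$-disks in $\mathring N$, with $r\geq0$.

- **(E1)** The $(r+1)$-cube $E(D,N\smallsetminus Q_\bullet)\to E^b(D,N\smallsetminus Q_\bullet)$ is $(r+1)(n-2)$-cartesian. This is the case of handle dimension zero of Goodwillie's multiple disjunction theorem for concordance embeddings [Go], transferred to block embeddings as in [GK, §7]. The general estimate, for handle dimensions $p$ and $q_i$, is $n-p-2+\sum_i(n-q_i-2)$.
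- **(E2)** The homotopy fibres of $E^b(D,N)\to E^h(D,N)$ are non-empty, and codimension zero inclusions of $N$ induce equivalences between them. By surgery, such a fibre is the space of trivializations of a normal invariant over $D$; see [GK, §§4–6] and [GKW, §3.4].

**Proposition 5.3.** *If $|S|=j\geq1$, the cube $\mathcal H$ is $j(n-2)$-cartesian. In particular $\mathcal H(\{x\})$ is $(n-3)$-connected.*

*Proof.* The map $f$ has degree $\pm1$ and is an isomorphism on $\pi_1$. By Hopf's cancellation argument, it is homotopic relative to the boundary to a map having $j$ regular values with a single preimage each. So $\mathcal H(S)$ is non-empty. Composing with one of its points reduces us to the case $M=N$, $f=\mathrm{id}$.

Define $\mathcal H^{\mathrm{lin}}(S)$ by requiring each $\varphi_x$ to be a linear isometry. This is the homotopy fibre of $E(D_S,N)\to E^h(D_S,N)$, where $D_S$ is a union of disks around $S$. The fibres of $\mathcal H^{\mathrm{lin}}(S)\to\mathcal H(S)$ are non-empty products indexed by $S$. Hence for $j\geq2$ the two cubes have the same total fibres.

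Let $j\geq 2$. Single out $x\in S$ and fix a point of $\mathcal H^{\mathrm{lin}}(S\smallsetminus x)$. By isotopy extension, the fibres of the maps forgetting $x$ form a cube of fibres of

$$E(D,N\smallsetminus Q_\bullet)\to E^h(D,N\smallsetminus Q_\bullet),$$

with $r=j-1$. The estimate follows from (E1) and (E2).

For $j=1$, compare $N$ with a closed disk $D'$ around $x$. By (E1) and (E2), both $\mathcal H^{\mathrm{lin}}_{D'}(x)$ and $\mathcal H^{\mathrm{lin}}_N(x)$ have $(n-2)$-connected maps to the same space. So the map between them is $(n-3)$-connected. They are the fibres of compatible maps from $\mathcal H_{D'}(x)$ and $\mathcal H_N(x)$ to the connected space $G(n)/O(n)$. Thus $\mathcal H_{D'}(x)\to\mathcal H_N(x)$ is $(n-3)$-connected too.

Finally, $\mathcal H_{D'}(x)$ is contractible, since there $\gamma$ is just a homotopy from $\varphi_x$ to the identity. ∎

### 5.3 Locality

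**Lemma 5.4.** *Let $U$ be a disjoint union of disks $D_x$ around the points of $S$, with $|S|\leq k$. Restriction to $S$ gives a map $\mathcal Q_{k+1}(U)\to\mathcal H(S)$. Its fibre over a point is the product, over $x\in S$, of the spaces of morphisms $X_{\leq k+1}(T_xM)\to X_{\leq k+1}(T_{y(x)}N)$ with sphere map $\varphi_x$.*

*Proof.* The category $X_J(U)$ is the disjoint union, over maps $J\to S$, of the products $\prod_xX_{J_x}(D_x)$. Each product has an initial object, given by the centres of the disks.

A space of natural lifts defined on $X(U)$ is therefore a limit over twisted arrows $I\to J$ of sets over $S$. If the terms of this limit do not depend on $J$, the limit is the term $I=J=S$, because $S$ is terminal. We apply this twice.

First, fix the restrictions $\sigma_x$ of $\sigma$ to the disks. Each consists of a point $y(x)\in N$ and a morphism $X_{\leq k+1}(T_xM)\to X_{\leq k+1}(T_{y(x)}N)$. To give $\sigma$ is to give natural lifts of $\prod_x\sigma_x$ through the projections

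$$X_I(\mathring N)\to\prod_xX_{I_x}(\mathring N).$$

By (1), this projection is an equivalence on undercategories at every point whose type is the partition into the $I_x$. So a lift is determined by its value on the initial object. The term for $I\to J$ is thus the fibre of $\mathrm{Conf}_{S'}(N)\to N^{S'}$, where $S'$ is the image of $I$ in $S$. Consequently $\sigma$ amounts to a point $y\in\mathrm{Conf}_S(N)$ together with the derivatives at the points of $S$.

Second, fix $\sigma$ and consider $\rho$. Cover $U^J\times M$ by $U^J\times U$, where $\rho$ is prescribed, and by the open set where the extra point differs from all the others. On exit paths, the projection of this open set to $U^J$ is a left fibration, with fibre $M\smallsetminus z$ over $z$. The same holds for $N$. So the term for $I\to J$ is the space of maps

$$M\smallsetminus z\to N\smallsetminus\sigma(z|_I),$$

natural in $z\in\prod_xX_{J_x}(D_x)$ and prescribed on $(U\smallsetminus z)\sqcup\partial M$.

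If $z_0$ is the initial object, then $M\smallsetminus z$ is the pushout of $M\smallsetminus z_0$ and $U\smallsetminus z$ along $U\smallsetminus z_0$. This is the coherence property of spaces of extensions, and it shows that only the value at $z_0$ matters. By excision, the term is the space of maps $M\smallsetminus S\to N\smallsetminus y(S')$ prescribed on $(U\smallsetminus S)\sqcup\partial M$. It does not depend on $J$.

Hence $\rho$ amounts to a map $\gamma$ extending $f|_{\partial M}$ and the sphere maps of the derivatives. Comparing with the definition of $\mathcal H(S)$ gives the result. ∎

### 5.4 Proof of theorem 5.2

For $j\leq k$, let $T_j$ be the limit of the spaces $\mathcal Q_{k+1}(U)$, where $U\subset O$ ranges over unions of at most $j$ disjoint disks. By lemma 5.4, the functor $\mathcal Q_{k+1}$ is isotopy invariant on these sets, and $T_0\simeq*$.

By Weiss's description of the layers [We, §§8–9], each fibre of $T_j\to T_{j-1}$ is a space of sections of a fibration over $\mathrm{Conf}_j(O)/\Sigma_j$, prescribed near the fat diagonal. The fibres of this fibration are total fibres of the cubes formed by $\mathcal Q_{k+1}$ on $j$ disks.

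We first find a point of $T_1$. By proposition 5.3, the fibration over $O$ with fibres $\mathcal H(x)$ has a section. Its sphere maps form a fibre homotopy equivalence $S(TM)\to S(f^*TN)$ over $O$. By theorem B, this is induced by an equivalence of bundles of $(k+1)$-truncated diagrams. By lemma 5.4, we obtain a point of $T_1$ whose derivative is an equivalence.

Now let $j\geq2$. By lemma 5.4, the total fibres are those of $\mathcal H$. They are $(j(n-2)-1)$-connected by proposition 5.3. The obstructions to a section therefore lie in degrees greater than $j(n-2)$, in the twisted $\Sigma_j$-equivariant cohomology of $O^j$ relative to its fat diagonal.

This pair is equivariantly equivalent to the corresponding pair for an $(n-2)$-dimensional complex. The latter has only free relative cells, of dimension at most $j(n-2)$. So the obstructions vanish and our point lifts to $T_k$.

Finally, for $|I|\leq k$ the categories $X_I(O)$ and $X_I(O;M)$ are the colimits of the $X_I(U)$ and $X_I(U;M)$, by the Seifert–van Kampen theorem for exit paths [HA, A.7.1]. A point of $T_k$ thus gives a point of $\mathcal Q_k(O)$. ∎

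## 6 Applications

### 6.1 Proof of theorem A

Apply theorem 5.2 to $O=\mathring M$. For $j<k$, the morphism $\sigma$ gives a map of Fadell–Neuwirth fibrations

$$\begin{array}{ccc}\mathrm{Conf}_{j+1}(M)&\longrightarrow&\mathrm{Conf}_{j+1}(N)\\ \downarrow&&\downarrow\\ \mathrm{Conf}_j(M)&\longrightarrow&\mathrm{Conf}_j(N).\end{array}$$

On the fibre over $S$ it is the map $\gamma$ of a point of $\mathcal H(S)$, hence an equivalence. By induction, $\sigma$ is an equivalence on all strata. Its derivative is an equivalence, so by (1) it is an equivalence of truncated diagrams.

In arity one it is homotopic to $f$, so in arity $k$ it covers $f^k$. The group $\Sigma_k$ acts freely on both configuration spaces. The coherently equivariant equivalence between them is therefore represented by an equivariant homotopy equivalence. ∎

### 6.2 Proof of corollary C

1. A smooth affine variety of dimension $m\geq3$ is the interior of a compact oriented $2m$-manifold. By the Andreotti–Frankel theorem, it has the homotopy type of a finite complex of dimension $m\leq2m-2$. A proper homotopy equivalence of interiors induces a homotopy equivalence of pairs, so theorem A applies.

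2. If $\dim M\geq3$, apply theorem A to $M\times D^2$. In lower dimensions, homotopy equivalent closed manifolds are diffeomorphic.

3. Let $f\colon M\to N$ be a homotopy equivalence of closed simply connected smooth $n$-manifolds. For $n\leq4$ they are homeomorphic, by the classification of surfaces and the theorems of Perelman and Freedman. Let $n\geq5$. By Poincaré duality, $O=M\smallsetminus\{\mathrm{pt}\}$ has the homotopy type of a finite $(n-2)$-complex. Theorem 5.2 gives a point $(\sigma,\rho)$ of $\mathcal Q_k(O)$.

   For $j\leq k$, the space $\mathrm{Conf}_j(M)$ is covered by the $j$ open sets
   $$A_i=\{x : x_l\in O\text{ for all }l\neq i\}.$$
   Any two of these meet in $\mathrm{Conf}_j(O)$. The functor $\rho$ extends $\sigma$ over each $A_i$. We thus get $\Sigma_j$-equivariant maps $\mathrm{Conf}_j(M)\to\mathrm{Conf}_j(N)$.

   These maps commute with forgetting the last point: on $A_j$ because $\rho$ covers $\sigma$, and on the other $A_i$ by naturality of $\rho$. Over a configuration in $O$, the induced map of fibres is again an equivalence $\gamma$. The induction of section 6.1 concludes the proof. ∎
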